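# Modified wave operators for the Einstein–Klein–Gordon system with large scattering data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the final state problem for the Einstein–Klein–Gordon system in 3+1 dimensions, with no smallness or symmetry assumption. The data are a Schwartz amplitude for the scalar field at timelike infinity and a polynomially decaying news tensor at null infinity. We construct an asymptotically flat, future causally geodesically complete solution attaining these data. It is unique in a natural regularity class once the gauge is fixed. The logarithmic phase correction and the ADM energy are explicit.

## 1. Introduction

With $8\pi G=1$ and unit mass, the Einstein–Klein–Gordon system is
$$\operatorname{Ric}(g)=d\phi\otimes d\phi+\tfrac12\phi^2g,\qquad \Box_g\phi=\phi. \tag{1.1}$$

### Previous results

Global stability of Minkowski space for (1.1) is due to LeFloch–Ma [LM], Q. Wang [W2] and Ionescu–Pausader [IP2]. The last work also proves modified scattering for small Cauchy data. Further asymptotics appear in [MWZ].

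The converse problem is to construct a solution with prescribed asymptotics. Ouyang [O] solved it for small data for the scalar wave–Klein–Gordon model of (1.1). Chen–Lindblad [CL] treated such models in physical space. Chen [C] treated the massive Maxwell–Klein–Gordon system, and Borges [B] a Dirac–wave system. Models of the vacuum equations were treated by Lindblad–Schlue [LS] and Yu [Y].

For the Einstein vacuum equations themselves, scattering constructions are known in several settings:

- for small data in space dimension at least four [W1];
- near a conformally smooth timelike infinity [CP];
- near spacelike infinity [KK];
- for black hole exteriors with exponentially decaying data [DHR].

To my knowledge, the existence of wave operators for (1.1) has been open even for small data.

### The result

Write $x=(t,y)\in\mathbb R^{1+3}$ and $\eta=\operatorname{diag}(-1,1,1,1)$. Put
$$r=|y|,\quad \omega=y/r,\quad u=t-r,\quad \rho=t+r,\quad M_T=\{t\ge T\}.$$
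In the cone $r<t$, put $\tau=\sqrt{t^2-r^2}$ and $V=x/\tau$. Then $V$ lies on the unit hyperboloid $\mathbb H$, whose volume element is $dV$.

**Scattering data** are a pair $(a,N)$ as follows.

- $a:\mathbb H\to\mathbb C$ is a Schwartz function of the spatial part of $V$.
- $N(u,\omega)$ is a smooth family of symmetric trace-free 2-tensors on $\mathbb S^2$. For some $\gamma>0$ and all $j,k$, it satisfies $|\partial_u^j\nabla_\omega^kN|\lesssim\langle u\rangle^{-1-\gamma-j}$.

We may assume $\gamma\le\frac12$. With $d=d(V,V')$ the hyperbolic distance, define
$$\vartheta(V)=-\frac1{16\pi}\int_{\mathbb H}\frac{e^{-2d}}{\sinh d}\,|a(V')|^2\,dV',\qquad \Theta=\tau+\vartheta(V)\log\tau. \tag{1.2}$$
Let $\phi_\infty=\tau^{-3/2}\operatorname{Re}(a(V)e^{i\Theta})$ for $r<t$, and $\phi_\infty=0$ otherwise.

**Theorem.** *For all scattering data $(a,N)$ there are $T\ge1$ and a smooth solution $(g,\phi)$ of (1.1) on $M_T$ with the following properties, for every $\varepsilon>0$.*

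1. *For all $\alpha$,*
$$|\partial^\alpha(\phi-\phi_\infty)|\lesssim\rho^{-3/2-\gamma+\varepsilon},\qquad \|\partial^\alpha(\phi-\phi_\infty)(t)\|_{L^2}\lesssim t^{-\gamma+\varepsilon}.$$
2. *The news is $N$. Precisely, for bounded $u$ we have $g^{-1}(du,du)=O(r^{-1-\gamma+\varepsilon})$. For $e,e'\in T_\omega\mathbb S^2$, as $r\to\infty$ with $(u,\omega)$ fixed,*
$$r\,\partial_tg(e,e')\to N(e,e'),\qquad r\operatorname{Riem}(\partial_t,e,\partial_t,e')\to-\tfrac12\partial_uN(e,e').$$
3. *We have $|g-\eta|\lesssim\rho^{-1}$. The slices $t=\mathrm{const}$ are asymptotically flat Cauchy surfaces, and $(M_T,g)$ is future causally geodesically complete.*
4. *The ADM energy equals*
$$\frac12\int_{\mathbb H}|a|^2V^0\,dV+\frac14\int_{\mathbb R\times\mathbb S^2}|N|^2\,du\,d\omega.$$
5. *The solution is admissible in the sense of Definition 4.1. Any two admissible solutions with the same data agree for large $t$.*

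The map $(a,N)\mapsto(g,\phi)$ is the modified wave operator. The theorem goes beyond the model results by solving the full Einstein equations, including the constraints. The data may be arbitrarily large, and no relation is imposed between $a$ and $N$. Uniqueness is asserted only in the admissible class, and asymptotic completeness is not claimed.

### Method

The starting point is the resonant system of Ouyang [O]. There, the *modulus* of the Klein–Gordon profile generates a long-range wave, and that wave changes only the *phase* of the profile. We use this triangular structure at every order of decay. We combine it with the weak null structure of Lindblad–Rodnianski [LR], in a triangular form similar to that of Hintz–Vasy [HV]. The critical part of the linearised equations is then nilpotent modulo faster decay (Lemma 4.3). Nilpotency replaces smallness and gives a solution to infinite order.

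As in nonlinear geometric optics [G], an energy estimate with a polynomial loss then produces an exact solution. That estimate uses a weight in $u$, as in [LS]. It also uses a factor $t^{1/2}$ between the two fields, corresponding to the half derivative in [IP1, O]. The gauge is DeTurck's [D].

## 2. Function classes and the advanced propagator

We work on $M_1$. Tensors are measured in Cartesian components. In flat expressions, indices are moved with $\eta$, the product $x\cdot x'$ is Minkowskian, and $\Box=-\partial_t^2+\Delta$. We write $|x|$ for the Euclidean norm and $u_\pm=\max(\pm u,0)$. An overdot denotes $\partial_u$.

Let $\ell=du$. We regard $N$ as a spacetime tensor, so $N\ell=0$ and $\operatorname{tr}N=0$. Fix a smooth cutoff $\zeta=\zeta(t/r)$ equal to $1$ for $t\le2r$ and to $0$ for $t\ge3r$. On the support of $d\zeta$ we have $u\approx\rho$.

Let $Z$ range over the translations, the Lorentz fields and the scaling field $Z_0=x^\mu\partial_\mu$. For a weight $w>0$, write $f\in\mathcal S(w)$ if $|Z^If|\le C_Iw$ for all $I$. Put
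$$\mathcal A(w)=\bigcap_{\varepsilon>0}\mathcal S(\rho^\varepsilon w),\qquad \mathcal S^{k,j}=\mathcal S(\rho^{-k}\langle u\rangle^{-j}),\qquad \mathcal A^{k,j}=\mathcal A(\rho^{-k}\langle u\rangle^{-j}).$$
A function is *rapidly decreasing* if all its derivatives are $O(\rho^{-n})$ for all $n$.

A smooth function on $\{t\ge0\}\setminus\{0\}$ that is homogeneous of degree $-k$ lies in $\mathcal S^{k,0}$. The standard vector field identities [H, Ch. VI] give
$$\partial\,\mathcal S(w)\subset\mathcal S\Big(\frac w{\langle u\rangle}\Big),\qquad \zeta(\partial_\mu-\ell_\mu\partial_t)\,\mathcal S(w)\subset\mathcal S\Big(\frac w\rho\Big),\qquad \Box\,\mathcal S(w)\subset\mathcal S\Big(\frac w{\rho\langle u\rangle}\Big). \tag{2.1}$$
If $F(u,\omega)$ satisfies $|\partial_u^j\nabla_\omega^kF|\lesssim\mu(u)\langle u\rangle^{-j}$ for all $j,k$, then
$$\zeta F\in\mathcal S(\mu(u)),\qquad \Box(F/r)=r^{-3}\Delta_\omega F. \tag{2.2}$$
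For the first claim, note that on such functions $Z_0=u\partial_u$ and $t\partial_i+y_i\partial_t=-\omega_iu\partial_u+(t/r)\nabla_{\omega,i}$.

The advanced propagator is
$$Gf(t,y)=-\frac1{4\pi}\int_{\mathbb R^3}\frac{f(t+|z|,y+z)}{|z|}\,dz.$$
On $\mathcal S^{k,0}$ with $k>2$ it is well defined and $\Box G=1$. It commutes with translations and Lorentz fields, and $Z_0G=G(Z_0+2)$.

**Lemma 2.1.** *For $k>1$ we have $G\Box=1$ on $\mathcal A^{k,0}$, and*
$$G\,\mathcal A^{k+1,1}\subset\mathcal A^{k,0},\qquad G\,\mathcal A^{k+1,2}\subset\mathcal A(\rho^{-k}\langle u_+\rangle^{-1}). \tag{2.3}$$
*For $k>0$,*
$$G\,\mathcal S^{k+2,0}\subset\mathcal S^{k,0},\qquad G\,\mathcal S(\rho^{-k-2}\langle u_+\rangle^{-\gamma})\subset\mathcal S(\rho^{-k-\gamma}\langle u_-\rangle^\gamma). \tag{2.4}$$

*Proof.* Apply Kirchhoff's formula backwards from time $t+s$. The boundary terms are $O(s^{1-k+\varepsilon})$, so letting $s\to\infty$ gives $G\Box=1$.

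By the commutation relations, only the undifferentiated bounds remain. Suppose $|f|\le\rho^{-k-1}\mu(u)$, with $k>1$ and $\mu$ bounded. The kernel of $G$ has one sign, so the formula for radial sources gives
$$|Gf|\lesssim\frac1r\int_u^\rho\mu(u')\,du'\int_\rho^\infty\rho'^{-k}\,d\rho'\lesssim\rho^{1-k}\bar\mu,$$
where $\bar\mu$ is the average of $\mu$ over $[u,\rho]$. If $r\le t/2$, every point of this interval is comparable to $\rho$. Otherwise its length is comparable to $\rho$. Hence for $\mu=\langle u\rangle^{-1}$, $\langle u\rangle^{-2}$, $1$ and $\langle u_+\rangle^{-\gamma}$, the average is bounded by a constant times
$$\rho^{-1}\log(2+\rho),\qquad \rho^{-1}\langle u_+\rangle^{-1},\qquad 1,\qquad \rho^{-\gamma}\langle u_-\rangle^\gamma,$$
respectively. ∎

## 3. The background metric

Let $(\beta h)_\nu=\partial^\mu h_{\mu\nu}-\frac12\partial_\nu\operatorname{tr}h$. The linearisation of the Ricci tensor at $\eta$ satisfies
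$$\operatorname{Ric}'(h)_{\mu\nu}=-\tfrac12\Box h_{\mu\nu}+\partial_{(\mu}(\beta h)_{\nu)},\qquad \beta\operatorname{Ric}'(h)=0.$$

### The field of the matter

The averaged matter source is
$$\Sigma=\tfrac12|a|^2\tau^{-3}\big(V\otimes V+\tfrac12\eta\big).$$
Extended by zero, it is smooth on $\{t\ge0\}\setminus\{0\}$ and homogeneous of degree $-3$. Moreover $\beta\Sigma=\frac12\operatorname{div}(|a|^2\tau^{-3}V\otimes V)=0$. Set
$$P=\frac12\int_{\mathbb H}|a|^2V\,dV,\qquad h^{\rm mat}_{\mu\nu}=-2G\Sigma_{\mu\nu}+\frac1{2\pi}\partial_{(\mu}\big(P_{\nu)}\log|x|\big).$$
The last term is pure gauge; it is a logarithmic translation [A]. Therefore $\operatorname{Ric}'(h^{\rm mat})=\Sigma$. Differentiation under the integral shows that $h^{\rm mat}$ is smooth on $\{t\ge0\}\setminus\{0\}$, including across the light cone. It is homogeneous of degree $-1$.

The kernel of $G$ is $-\frac1{2\pi}\delta\big((x'-x)\cdot(x'-x)\big)\mathbf 1_{t'>t}$. Writing $x'=sV'$ and integrating in $s$ gives
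$$-2G\Sigma(x)=\frac1{4\pi}\int_{\mathbb H}\frac{|a(V')|^2\,(V'\otimes V'+\frac12\eta)}{\sqrt{(V'\cdot x)^2+x\cdot x}}\,dV'.$$
On the light cone, contraction with $x\otimes x$ gives $-P\cdot x/2\pi$. The gauge term contributes $P\cdot x/2\pi$ everywhere. Inside the cone, use $-V\cdot V'=\cosh d$ and
$$\frac{\cosh^2d-\frac12}{\sinh d}-\cosh d=\frac{e^{-2d}}{2\sinh d}.$$
The first fraction is the kernel of Weinberg's gravitational Coulomb phase [We]. We obtain
$$h^{\rm mat}(x,x)=0\ \text{ for }r=t,\qquad h^{\rm mat}(V,V)=-2\vartheta/\tau\ \text{ for }r<t. \tag{3.1}$$

### Adding radiation

Define
$$\Xi=-\int_u^\infty N\,du',\qquad H_0=h^{\rm mat}(1,\omega)+\Xi,$$
$$\mathfrak n=\tfrac14|N|^2+\tfrac14\partial_u^2\big(H_0^{\mu\nu}H_{0\,\mu\nu}\big),\qquad \mathfrak m=\int_u^\infty\mathfrak n\,du',\qquad H=H_0+\mathfrak m\,\ell\otimes\ell.$$
The hypothesis of (2.2) holds for $\Xi$ and $\mathfrak m$ with $\mu=\langle u_+\rangle^{-\gamma}$, and for $\mathfrak n$ with $\mu=\langle u\rangle^{-2-\gamma}$. By (3.1),
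$$H(\ell,\ell)=0,\qquad \dot H=N-\mathfrak n\,\ell\otimes\ell,\qquad \dot H\ell=0,\qquad \operatorname{tr}\dot H=0. \tag{3.2}$$

**Proposition 3.1.** *There is a symmetric tensor $h\in\mathcal S^{1,0}$ such that*
$$h-\zeta H/r\in\mathcal S^{1+\gamma,-1},\qquad h-h^{\rm mat}\in\mathcal S(\rho^{-1}\langle u_+\rangle^{-\gamma}), \tag{3.3}$$
$$\operatorname{Ric}'(h)-\Sigma-\zeta r^{-2}\mathfrak n\,\ell\otimes\ell\in\mathcal S^{3,1}. \tag{3.4}$$
*Let $g_0$ be a Lorentzian metric with $g_0^{\mu\nu}=\eta^{\mu\nu}-h^{\mu\nu}$ outside a compact set. Then*
$$\operatorname{Ric}(g_0)-\Sigma\in\mathcal S^{2+\gamma,1}. \tag{3.5}$$

*Proof.* **Step 1: free radiation.** Let $k_1=\zeta\Xi/r$. By (2.1) and (2.2), $\Box k_1\in\mathcal S(\rho^{-3}\langle u_+\rangle^{-\gamma})$ and $\beta k_1\in\mathcal S^{2,0}$. Put $h_1=k_1-G\Box k_1$. Then $\Box h_1=0$, and $\beta h_1=(1-G\Box)\beta k_1=0$ by Lemma 2.1. Thus $\operatorname{Ric}'(h_1)=0$.

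**Step 2: mass loss.** The vector $\ell^\mu\partial_\mu=-(\partial_t+\partial_r)$ annihilates functions of $(u,\omega)$. Hence
$$\beta(r^{-1}\mathfrak m\,\ell\otimes\ell)=-r^{-2}\mathfrak m\,\ell,\qquad \beta(r^{-2}\mathfrak n\,\ell\otimes\ell)=0.$$
Let $k_2=\zeta r^{-1}\mathfrak m\,\ell\otimes\ell$ and $f=\operatorname{Ric}'(k_2)-\zeta r^{-2}\mathfrak n\,\ell\otimes\ell$. The first identity and (2.2) give $f\in\mathcal S(\rho^{-3}\langle u_+\rangle^{-\gamma})$. The second gives
$$\beta f=-(\ell^\mu\partial_\mu\zeta)\,r^{-2}\mathfrak n\,\ell\in\mathcal S^{5,0}.$$
For $h_2=k_2+2Gf$ it follows that
$$\operatorname{Ric}'(h_2)_{\mu\nu}-\zeta r^{-2}\mathfrak n\,\ell_\mu\ell_\nu=2\partial_{(\mu}(G\beta f)_{\nu)}\in\mathcal S^{3,1}.$$

**Step 3: the sum.** The tensor $h=h^{\rm mat}+h_1+h_2$ satisfies (3.4). By (2.4), both $G\Box k_1$ and $Gf$ lie in $\mathcal S(\rho^{-1-\gamma}\langle u_-\rangle^\gamma)$. This class is contained in both classes in (3.3).

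The tensor $h^{\rm mat}-\zeta h^{\rm mat}(1,\omega)/r$ is smooth, homogeneous of degree $-1$, and zero on the light cone. It is therefore $x\cdot x$ times a smooth homogeneous tensor of degree $-3$, so it lies in $\mathcal S^{2,-1}$. This proves (3.3) and $h\in\mathcal S^{1,0}$. Differentiating gives
$$\partial h-\zeta r^{-1}\ell\otimes\dot H\in\mathcal S^{1+\gamma,0},\qquad \partial^2h-\zeta r^{-1}\ell\otimes\ell\otimes\ddot H\in\mathcal S^{1+\gamma,1}. \tag{3.6}$$

**Step 4: nonlinear terms.** The terms of $\operatorname{Ric}(g_0)$ of order at least three in $h$ lie in $\mathcal S^{3,2}$. The quadratic part is a constant-coefficient expression in $h\,\partial^2h$ and $\partial h\,\partial h$. By (3.3) and (3.6), modulo $\mathcal S^{2+\gamma,1}$ it equals $\zeta^2r^{-2}$ times the coefficient of $s^2$ in $\operatorname{Ric}(\tilde g)$. Here $\tilde g$ is the plane wave
$$\tilde g^{-1}=\eta^{-1}-sH(\ell\cdot x,\omega),$$
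with $\omega$ and $\ell$ frozen.

Let $k=\tilde g^{-1}\ell$ and $J=\tilde g^{-1}\dot{\tilde g}=s\dot H\tilde g$. By (3.2), $\ell(k)=0$, $\dot{\tilde g}k=0$ and $\ell_\lambda J^\lambda_\mu=0$. The Christoffel symbols are $\frac12(\ell_\mu J^\lambda_\nu+\ell_\nu J^\lambda_\mu-k^\lambda\dot{\tilde g}_{\mu\nu})$. Hence
$$\operatorname{Ric}(\tilde g)=-\big(\tfrac12\partial_u\operatorname{tr}J+\tfrac14\operatorname{tr}J^2\big)\,\ell\otimes\ell.$$
Now $\operatorname{tr}J=\frac12s^2\partial_u(H^{\mu\nu}H_{\mu\nu})+O(s^3)$ and $\operatorname{tr}J^2=s^2|N|^2+O(s^3)$. Also $H^{\mu\nu}H_{\mu\nu}=H_0^{\mu\nu}H_{0\,\mu\nu}$, because $H_0(\ell,\ell)=0$. The coefficient of $s^2$ is therefore $-\mathfrak n\,\ell\otimes\ell$. Since $(\zeta-\zeta^2)r^{-2}\mathfrak n\in\mathcal S^{4,0}$, (3.5) follows from (3.4). ∎

### The linearised operator

Fix $g_0$, and let $\bar\nabla$ and $\bar\Gamma$ be its connection and Christoffel symbols. We use the convention $\operatorname{Ric}_{\mu\nu}=g^{\alpha\beta}R_{\mu\alpha\nu\beta}$. The Lichnerowicz operator of $g_0$ is
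$$(\Delta_L\psi)_{\mu\nu}=\bar\nabla^\alpha\bar\nabla_\alpha\psi_{\mu\nu}+2R_{\mu\alpha\nu\beta}\psi^{\alpha\beta}-2\operatorname{Ric}^\alpha{}_{(\mu}\psi_{\nu)\alpha}.$$
Define
$$(K\psi)_{\mu\nu}=\frac\zeta r\Big(2\ell_{(\mu}\dot N_{\nu)\alpha}\psi^{\alpha\beta}\ell_\beta-\psi(\ell,\ell)\dot N_{\mu\nu}-\ell_\mu\ell_\nu\dot N_{\alpha\beta}\psi^{\alpha\beta}\Big).$$
The coefficients of $K$ lie in $\mathcal S^{1,2}$.

**Lemma 3.2.** *For any tensor $\psi\in\mathcal A^{k,0}$, we have $\bar\nabla^\alpha\bar\nabla_\alpha\psi-\Box\psi\in\mathcal A^{k+1+\gamma,1}$. For symmetric 2-tensors, $\Delta_L\psi-\Box\psi-K\psi$ lies in the same class.*

*Proof.* By (3.6),
$$\bar\Gamma^\lambda_{\mu\nu}=\frac\zeta{2r}\big(\ell_\mu\dot H^\lambda_\nu+\ell_\nu\dot H^\lambda_\mu-\ell^\lambda\dot H_{\mu\nu}\big)\mod\mathcal S^{1+\gamma,0}. \tag{3.7}$$
By (3.2), every trace of the displayed term vanishes, as does every contraction of it with $\ell$. On the support of $\zeta$, (2.1) gives
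$$\partial_\alpha\psi=\ell_\alpha\partial_t\psi\mod\mathcal A^{k+1,0},\qquad \partial_\alpha\partial_\beta\psi=\ell_\alpha\ell_\beta\partial_t^2\psi\mod\mathcal A^{k+1,1}.$$
Using also (3.3) and $H(\ell,\ell)=0$, we see that each of
$$h^{\alpha\beta}\partial_\alpha\partial_\beta\psi,\qquad \bar\Gamma^\lambda_{\alpha\mu}\partial^\alpha\psi,\qquad \eta^{\alpha\beta}\bar\Gamma^\lambda_{\alpha\beta}\partial_\lambda\psi,\qquad (\partial^\alpha\bar\Gamma^\lambda_{\alpha\mu})\psi$$
lies in $\mathcal A^{k+1+\gamma,1}$. All other terms are at least quadratic in $h$ and lie in $\mathcal A^{k+2,2}$. This proves the first claim.

By (3.5), $\operatorname{Ric}(g_0)\in\mathcal S^{2,1}$. Moreover,
$$2R_{\mu\alpha\nu\beta}=\partial_\alpha\partial_\nu h_{\mu\beta}+\partial_\mu\partial_\beta h_{\alpha\nu}-\partial_\alpha\partial_\beta h_{\mu\nu}-\partial_\mu\partial_\nu h_{\alpha\beta}\mod\mathcal S^{2,2}. \tag{3.8}$$
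Insert (3.6). The $\ell\otimes\ell$ part of $\ddot H$ cancels, and the remaining part gives $K$. ∎

**Lemma 3.3.** *For $k>1$, $GK$ preserves $\mathcal A^{k,0}$, and $(GK)^3\mathcal A^{k,0}\subset\mathcal A^{k+\gamma,0}$.*

*Proof.* The first claim follows from (2.3). So does the inclusion $GK\mathcal N\subset\mathcal A^{k+\gamma,0}\subset\mathcal N$, where $\mathcal N=\mathcal A^{k+\gamma,-1}$.

Choose projections, smooth in $\omega$, onto $\{\psi:\psi\ell=0\}$ and onto $\mathbb R\,\ell\otimes\ell$. Multiply them by a cutoff in $t/r$ that equals $1$ on $\operatorname{supp}\zeta$ and vanishes near $r=0$. Call the results $\Pi_1$ and $\Pi_2$. The formula for $K$ gives
$$K=\Pi_1K,\qquad K\Pi_1=\Pi_2K\Pi_1,\qquad K\Pi_2=0.$$

Let $f\in\mathcal A^{k+1,2}$. Near the light cone, $[\Box,\Pi_i]$ contains only angular derivatives. Thus (2.3) gives $[\Box,\Pi_i]Gf\in\mathcal A(\rho^{-k-2}\langle u_+\rangle^{-1})$. By $G\Box=1$ and (2.4),
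$$\Pi_iGf-G\Pi_if=G[\Box,\Pi_i]Gf\in\mathcal N.$$
Consequently, modulo $\mathcal N$, we have $GK\psi=\Pi_1GK\psi$ and $(GK)^2\psi=\Pi_2GK\Pi_1GK\psi$. Apply $GK$ once more and use $K\Pi_2=0$. ∎

## 4. A solution to infinite order

Define the gauge vector $W^\lambda=g^{\alpha\beta}\big(\Gamma(g)^\lambda_{\alpha\beta}-\bar\Gamma^\lambda_{\alpha\beta}\big)$ and the reduced operators
$$E_1=-2\operatorname{Ric}(g)+\mathcal L_Wg+2\,d\phi\otimes d\phi+\phi^2g,\qquad E_2=g^{\alpha\beta}\bar\nabla_\alpha\partial_\beta\phi-\phi.$$
The system $E=(E_1,E_2)=0$ is a quasilinear wave system with principal part $g^{\alpha\beta}\partial_\alpha\partial_\beta$. Since $E_2=\Box_g\phi-\phi+W\phi$, it reduces to (1.1) when $W=0$. Identifying $W$ with a one-form using $g$, the contracted Bianchi identity gives
$$\Box_gW+\operatorname{Ric}(g)W-2(W\phi)\,d\phi=\operatorname{div}_g\big(E_1-\tfrac12g\operatorname{tr}_gE_1\big)-2E_2\,d\phi. \tag{4.1}$$

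### Profiles

We introduce an independent variable $\theta\in\mathbb R/2\pi\mathbb Z$ for the oscillation. Let $\mathcal F^k$ consist of the smooth functions $p(x,\theta)$ that vanish for $r\ge t$ and satisfy
$$|\partial_x^\alpha\partial_\theta^jp|\lesssim\rho^{\varepsilon-k-|\alpha|}\quad\text{for all }\alpha,\ j,\ \varepsilon>0.$$
By Taylor's formula at the light cone, these bounds also hold with any extra factor $(\tau/t)^n$. Let $\mathcal F^k_*$ be the subspace with zero mean in $\theta$.

Let $\mathcal T^k$ consist of the functions on the open cone that satisfy the same bounds with a loss $(t/\tau)^{n(\alpha,j)}$. Then $\mathcal T^j\mathcal F^k\subset\mathcal F^{j+k}$. Since $\tau^2=u\rho$, elements of $\mathcal A(\rho^{-k}\langle u_+\rangle^{-j})$ restrict to elements of $\mathcal T^{k+j}$ for $j\ge0$.

We have $V,\log\tau\in\mathcal T^0$, and $\vartheta\in\mathcal T^0$ by (3.1). From (3.1) and (3.3),
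$$\partial_\mu\Theta+V_\mu\in\mathcal T^1,\qquad \Box\Theta+3/\tau\in\mathcal T^2,\qquad g_0^{-1}(d\Theta,d\Theta)+1\in\mathcal T^{1+\gamma}. \tag{4.2}$$
Indeed, the last expression equals $-2\vartheta/\tau-h^{\rm mat}(V,V)=0$ modulo $\mathcal T^{1+\gamma}$.

A *profile* is a sum $f(x)+p(x,\theta)$ with $p$ in some $\mathcal F^k$. Its *evaluation* is the smooth function $f(x)+p(x,\Theta(x))$. Differential operators act on profiles through
$$D_\mu=\partial_\mu+(\partial_\mu\Theta)\,\partial_\theta.$$
The $D_\mu$ are commuting derivations, so identities such as (4.1) hold for profiles. On $\mathcal F^k$ we have $D_\mu=-V_\mu\partial_\theta$ modulo $\mathcal F^{k+1}$.

For $\kappa>0$, define the following spaces of real profiles. The first two are tensor valued and the last two are scalar.
$$X^1_\kappa=\mathcal A^{1+\kappa,0}\oplus\mathcal F_*^{5/2+\kappa},\qquad Y^1_\kappa=\mathcal A^{2+\kappa,1}\oplus\mathcal F_*^{5/2+\kappa},$$
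$$X^2_\kappa=\{\operatorname{Re}(be^{i\theta})+q\},\qquad Y^2_\kappa=\mathcal F^{5/2+\kappa}.$$
Here $b\in\mathcal F^{3/2+\kappa}$ is complex and independent of $\theta$, and $q\in\mathcal F^{5/2+\kappa}$ has no $e^{\pm i\theta}$ modes. Put $X_\kappa=X^1_\kappa\times X^2_\kappa$ and $Y_\kappa=Y^1_\kappa\times Y^2_\kappa$. The subscript $\infty$ denotes the intersection over all $\kappa$.

Let $b_0=\tau^{-3/2}a$ and $\phi_0=\operatorname{Re}(b_0e^{i\theta})$. For $U\in X_\gamma$, let $E(U)$ be the value of $E$ at $(g,\phi)=(g_0,\phi_0)+U$. The metric $g$ is close to $\eta$ outside a compact set. On that set we cut off $E(U)$, and every other expression involving $g^{-1}$. The choice of cutoff only affects terms in $Y_\infty$.

**Definition 4.1.** A solution of (1.1) on some $M_T$ is *admissible* with data $(a,N)$ if $W=0$ and $(g-g_0,\phi-\phi_\infty)$ is the evaluation of an element of $X_\gamma$ plus a rapidly decreasing function.

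We need one product rule. For $j\ge0$ put $\mathcal P^{k,j}=\mathcal A^{k,j}+\mathcal F^{k+j}$. Both indices add under multiplication, and $\mathcal P^{2+\kappa,1}\subset Y^1_\kappa$. A smooth function of elements of $\mathcal P^{1,0}$ is a constant plus an element of $\mathcal P^{1,0}$. For $\Psi\in X^1_\kappa$ we have
$$\Psi\in\mathcal P^{1+\kappa,0},\qquad D\Psi,\ D^2\Psi\in\mathcal P^{1+\kappa,1},\qquad \partial g_0,\ \partial^2g_0\in\mathcal P^{1,1}.$$
This gives the following rule.

**(P)** Consider a product of such factors, with a coefficient depending smoothly on the undifferentiated metrics. Suppose one factor comes from $X^1_\kappa$, another comes from $X^1_\gamma$, and at least one factor is differentiated. Then the product lies in $Y^1_{\kappa+\gamma}$.

### The triangular structure

Let $\mathcal D=\tau^{-1}(Z_0+\frac32)$. Define $L=(L_1,L_2)$ by
$$L_1(\psi+p)=\Box\psi-\partial_\theta^2p,\qquad L_2\big(\operatorname{Re}(be^{i\theta})+q\big)=\operatorname{Re}(-2i\,\mathcal Db\;e^{i\theta})-(\partial_\theta^2+1)q.$$
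Then $L:X_\kappa\to Y_\kappa$ is bijective, and its inverse does not depend on $\kappa$. For $\psi$ this is Lemma 2.1. For $p$ and $q$ it follows from Fourier series. For $b$, the inverse of $\mathcal D$ is
$$\mathcal D^{-1}f(x)=-\int_1^\infty\lambda^{1/2}(\tau f)(\lambda x)\,d\lambda.$$
Since $\gamma\le\frac12$, we have $\mathcal F^{7/2+\kappa}\subset Y^1_{\kappa+\gamma}$. Lemma 3.2 and (4.2) therefore give
$$\bar\nabla^\alpha\bar\nabla_\alpha\Psi-L_1\Psi\in Y^1_{\kappa+\gamma}\qquad\text{for }\Psi\in X^1_\kappa. \tag{4.3}$$

The critical interactions form the operator $\mathcal K:X_\kappa\to Y_\kappa$ given by
$$\mathcal K\big(\psi+p,\ \operatorname{Re}(be^{i\theta})+q\big)=\Big(K\psi+\operatorname{Re}(\bar b_0b)(2V\otimes V+\eta),\ \ \psi(V,V)\phi_0\Big).$$

**Lemma 4.2.** *We have $E(0)\in Y_\gamma$. If $U,U'\in X_\gamma$ and $U-U'\in X_\kappa$ with $\kappa\ge\gamma$, then*
$$E(U)-E(U')-(L+\mathcal K)(U-U')\in Y_{\kappa+\gamma}. \tag{4.4}$$

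*Proof.* Write $U-U'=(\psi+p,\operatorname{Re}(be^{i\theta})+q)$.

*Geometric terms.* Let $\mathcal G(g)=-2\operatorname{Ric}(g)+\mathcal L_Wg$. Then $\mathcal G(g_0)=-2\Sigma$ modulo $Y^1_\gamma$, by (3.5). The linearisation of $\mathcal G$ at $g_0$ is $\Delta_L$, and each monomial of $\mathcal G$ contains two derivatives. Taylor's formula, (P), Lemma 3.2 and (4.3) give, modulo $Y^1_{\kappa+\gamma}$,
$$\mathcal G(g)-\mathcal G(g')=\Delta_L(\psi+p)=L_1(\psi+p)+K\psi.$$

*Matter terms.* Let $\mathcal M(U)=2D\phi\otimes D\phi+\phi^2g$. If $\phi=\operatorname{Re}(Be^{i\theta})$, the mean of $2(\partial_\theta\phi)^2V\otimes V+\phi^2\eta$ is $|B|^2(V\otimes V+\frac12\eta)$. This has two consequences.

- $\mathcal M(0)\in\mathcal F^3$ has mean $2\Sigma$ modulo $\mathcal F^4$.
- $\mathcal M(U)-\mathcal M(U')\in\mathcal F^{3+\kappa}$ has mean $\operatorname{Re}(\bar b_0b)(2V\otimes V+\eta)$ modulo $\mathcal F^{3+\kappa+\gamma}$.

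The mean-zero parts lie in $\mathcal F^3_*\subset Y^1_\gamma$ and $\mathcal F_*^{3+\kappa}\subset Y^1_{\kappa+\gamma}$, respectively. This proves both claims for $E_1$.

*Scalar equation.* Let $\mathcal Q_g=g^{\alpha\beta}\bar\nabla_\alpha D_\beta-1$. We have $\bar\Gamma\in\mathcal T^2$ and $g^{-1}-g_0^{-1}\in\mathcal T^{1+\gamma}$. For $B\in\mathcal F^k$ independent of $\theta$, (4.2) gives
$$\mathcal Q_g(Be^{i\theta})=-2i\,\mathcal DB\;e^{i\theta}\mod\mathcal F^{k+1+\gamma}.$$
It also gives $\mathcal Q_gq=-(\partial_\theta^2+1)q$ modulo $\mathcal F^{7/2+\kappa}$. Since $\mathcal Db_0=0$, we get $E_2(0)\in Y^2_\gamma$. Finally,
$$E_2(U)-E_2(U')=\mathcal Q_g(\phi-\phi')+(g^{\alpha\beta}-g'^{\alpha\beta})\bar\nabla_\alpha D_\beta\phi'.$$
The first term is $L_2(\phi-\phi')$ modulo $Y^2_{\kappa+\gamma}$. In the second term, the two factors are $-\psi^{\alpha\beta}$ modulo $\mathcal T^{2+\kappa}$ and $-V_\alpha V_\beta\phi_0$ modulo $\mathcal F^{3/2+\gamma}$. Their product is $\psi(V,V)\phi_0$ modulo $Y^2_{\kappa+\gamma}$. ∎

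**Lemma 4.3.** *The operator $S=L^{-1}\mathcal K$ preserves each $X_\kappa$, and $S^5X_\kappa\subset X_{\kappa+\gamma}$.*

*Proof.* Write $S$ in blocks $S_{ij}:X^j_\kappa\to X^i_\kappa$. Then $S_{11}(\psi+p)=GK\psi$ and $S_{22}=0$.

The decaying solution of $-2i\mathcal Db=\psi(V,V)b_0$ is
$$b=i\sigma b_0,\qquad \sigma=-\frac12\int_\tau^\infty\psi_{\mu\nu}(sV)V^\mu V^\nu\,ds.$$
Since $\sigma$ is real, $\operatorname{Re}(\bar b_0b)=0$. Thus $S_{12}S_{21}=0$.

It follows that a product $S_{i_5i_4}\cdots S_{i_1i_0}$ vanishes unless $i_1=\dots=i_4=1$. In that case it contains $S_{11}^3$, which gains $\gamma$ by Lemma 3.3. ∎

**Proposition 4.4.** *There is $U\in X_\gamma$ with $E(U)\in Y_\infty$. It is unique modulo $X_\infty$, and its gauge vector lies in $X^1_\infty$.*

*Proof.* **Existence.** Put $U_0=0$, $d_j=-L^{-1}E(U_j)$ and $U_{j+1}=U_j+d_j$. By Lemma 4.2, all of these lie in $X_\gamma$. If $d_j\in X_\kappa$, then (4.4) gives $d_{j+1}=-Sd_j$ modulo $X_{\kappa+\gamma}$. Hence $d_{j+5}\in X_{\kappa+\gamma}$ by Lemma 4.3. Therefore $d_j\in X_{\kappa_j}$ with $\kappa_j=\gamma(1+\lfloor j/5\rfloor)$.

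We sum the $d_j$ by Borel's method. Multiply $d_j$ by a fixed cutoff rescaled to $|x|\ge R_j$. Because of the $\rho^\varepsilon$ in the definitions, the product tends to $0$ in every seminorm of $X_{\kappa_j}$ as $R_j\to\infty$. Choose $R_j$ so that it is at most $2^{-j}$ in the first $j$ seminorms of each $X_{\kappa_i}$ with $i\le j$. The sum $U$ satisfies $U-U_j\in X_{\kappa_j}$ for all $j$. Since $E(U_j)=-Ld_j$, (4.4) gives $E(U)\in Y_\infty$.

**Uniqueness.** If $U'$ is another solution and $U-U'\in X_\kappa$, then $U-U'=-S(U-U')$ modulo $X_{\kappa+\gamma}$. Iterating five times gives $U-U'\in X_{\kappa+\gamma}$. Now induct on $\kappa$.

**Gauge.** The vector $W$ is linear in $\bar\nabla(g-g_0)$, with coefficients smooth in $g$. Hence $W\in X^1_\gamma$. Suppose $W\in X^1_\kappa$. The left side of (4.1) equals $L_1W$ modulo $Y^1_{\kappa+\gamma}$. This follows from (4.3), (P), $\operatorname{Ric}(g_0)\in\mathcal S^{2,1}$ and $D\phi\in\mathcal F^{3/2}$. The right side lies in $Y^1_\infty$. So $W\in X^1_{\kappa+\gamma}$, and we again induct. ∎

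The operator $L^{-1}$ uses only values at the same or later times. Thus this section holds equally on any $M_T$.

## 5. The exact solution

Let $(g_*,\phi_*)$ be the evaluation of $(g_0,\phi_0)+U$, with $U$ from Proposition 4.4. Its residual $E$ and its gauge vector are rapidly decreasing. For all $\alpha$,
$$|\partial^\alpha(g_*-\eta)|+|\partial^\alpha(g_0-\eta)|\lesssim\rho^{-1}\langle u\rangle^{-|\alpha|}+\rho^{-5/2},\qquad |\partial^\alpha\phi_*|\lesssim\rho^{-3/2}. \tag{5.1}$$
These bounds have no $\rho^\varepsilon$ loss. Indeed, $h\in\mathcal S^{1,0}$, the leading amplitudes $V^\alpha b_0$ are smooth and homogeneous, and all other terms decay faster.

### An energy estimate

Let $A^{\alpha\beta}$ be symmetric and close to $\eta^{\alpha\beta}$, with $A^{00}=-1$ and $|A-\eta|+|\partial A|\lesssim1/t$. Put
$$\Box_A=A^{\alpha\beta}\partial_\alpha\partial_\beta,\qquad e[f]=|\partial_tf|^2+A^{ij}\partial_if\,\partial_jf,\qquad w=1+u_+^2.$$

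**Lemma 5.1.** *Let $\xi,\chi$ be smooth vector-valued functions, rapidly decreasing in $y$, such that*
$$\begin{aligned}|\Box_A\xi|&\lesssim t^{-1}|\partial\xi|+(t^{-1}\langle u\rangle^{-2}+t^{-2})|\xi|+t^{-3/2}(|\chi|+|\partial\chi|)+F,\\ |\Box_A\chi-\chi|&\lesssim t^{-1}(|\chi|+|\partial\chi|)+t^{-3/2}(|\xi|+|\partial\xi|)+F.\end{aligned} \tag{5.2}$$
*For $n\ge0$ define*
$$\mathcal E_n(t)=\int\rho^{2n}w\,\big(t\,e[\xi]+t^{-1}|\xi|^2+e[\chi]+|\chi|^2\big)\,dy.$$
*Then*
$$-\mathcal E_n'\le C_nt^{-1}\mathcal E_n+C_nt^{3/2}\mathcal E_n^{1/2}\|\rho^nF\|_{L^2}.$$

*Proof.* We first prove the Hardy inequality
$$\int\langle u\rangle^{-2}|f|^2\,dy\lesssim\int w\,\big(|\partial_rf|^2+t^{-2}|f|^2\big)\,dy. \tag{5.3}$$
On $r\le t/2$ it is immediate. For the rest, put $\Phi=r\zeta f$ and $B(u)=\frac\pi2+\arctan u$. Integration by parts gives $\int B'\Phi^2\,dr=2\int B\Phi\,\partial_r\Phi\,dr$. We have $B'=\langle u\rangle^{-2}$, $B^2/B'\lesssim w$ and $|\partial_r\Phi|\lesssim r(|\partial_rf|+|f|/t)$. Cauchy–Schwarz now gives (5.3).

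Next, for $m\in\{0,1\}$ put $J^0=e[f]+m|f|^2$ and $J^i=-2A^{i\beta}\partial_\beta f\,\partial_tf$. Then
$$\partial_\alpha J^\alpha=-2\partial_tf\,(\Box_Af-mf)+O(t^{-1}|\partial f|^2),\qquad \ell_\alpha J^\alpha\ge-Ct^{-1}|\partial f|^2.$$
The second bound holds because $\ell_\alpha J^\alpha\ge0$ when $A=\eta$. Since $0\le w'\le w$ and $|\partial\rho^{2n}|\lesssim\rho^{2n}/t$, we obtain
$$-\frac d{dt}\int\rho^{2n}wJ^0\le\frac{C_n}t\int\rho^{2n}wJ^0+2\int\rho^{2n}w\,|\partial_tf|\,|\Box_Af-mf|.$$

Apply this to $\xi$ with $m=0$, multiplied by $t$, and to $\chi$ with $m=1$. Write $\|\cdot\|$ for the norm of $L^2(\rho^{2n}w\,dy)$. Since $w\le\langle u\rangle^2$, applying (5.3) to $\rho^n\xi$ gives $t^{1/2}\|\langle u\rangle^{-2}\xi\|\lesssim\mathcal E_n^{1/2}$. Since also $w\le2t^2$, (5.2) yields
$$t^{1/2}\|\Box_A\xi\|+\|\Box_A\chi-\chi\|\lesssim t^{-1}\mathcal E_n^{1/2}+t^{3/2}\|\rho^nF\|_{L^2}.$$
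Finally, the weight $\rho^{2n}w$ increases with $t$, so
$$-\frac d{dt}\big(t^{-1}\|\xi\|^2\big)\le t^{-2}\|\xi\|^2+2t^{-1}\|\xi\|\,\|\partial_t\xi\|\lesssim t^{-1}\mathcal E_n.$$
Adding these estimates proves the lemma. ∎

If $F=0$, the lemma gives $\mathcal E_0(t)\le(t'/t)^{C_0}\mathcal E_0(t')$ for $t'\ge t$. Hence **a rapidly decreasing solution of (5.2) with $F=0$ vanishes.**

### Removing the residual

Write $(g,\phi)=(g_*,\phi_*)+v$ with $v=(\xi,\chi)$. Apart from its principal part, $E_1$ is a sum of smooth functions of $(g,g_0)$ multiplied by
$$\partial g\,\partial g,\quad \partial g\,\partial g_0,\quad \partial g_0\,\partial g_0,\quad \partial^2g_0,\quad \partial\phi\,\partial\phi\quad\text{or}\quad\phi^2.$$
Divide $E=0$ by $-g^{00}$ and put $A^{\alpha\beta}(x,\xi)=-g^{\alpha\beta}/g^{00}$. Taylor's formula turns the system into
$$\begin{aligned}\Box_A\xi&=B_1\partial\xi+B_2\xi+B_3(\chi,\partial\chi)+Q_1+f_1,\\ \Box_A\chi-\chi&=B_4(\chi,\partial\chi)+B_5\xi+Q_2+f_2.\end{aligned} \tag{5.4}$$
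Here $f=(f_1,f_2)$ is a fixed rapidly decreasing function. Each $Q_i(x,v,\partial v)$ vanishes to second order at $(v,\partial v)=0$, and has bounded derivatives of all orders for small $(v,\partial v)$. By (5.1), the matrices $B_i(x)$ and all their derivatives satisfy
$$B_1,B_4=O(t^{-1}),\qquad B_2=O(t^{-1}\langle u\rangle^{-2}+t^{-2}),\qquad B_3,B_5=O(t^{-3/2}).$$

Cut $f$ off smoothly to $|x|\le j$, with bounds uniform in $j$, and solve (5.4) backwards from zero data at $t=j$. We use the standard local theory of quasilinear wave systems [H, §6.4]. It gives a smooth solution $v_j$, compactly supported in $y$, which continues as long as its $H^4\times H^3$ norm stays small.

Put $\|v\|_s=\|v\|_{H^s}+\|\partial v\|_{H^s}$. For $t\ge T$, make the bootstrap assumption $\|v_j\|_3\le t^{-4}$. It implies $|v_j|+|\partial v_j|+|\partial_y\partial v_j|\lesssim t^{-4}$.

Apply $\partial_y^\alpha$ to (5.4) for $|\alpha|\le s$. Since $A^{00}=-1$, the commutators contain no second time derivatives. The commutators with $A(x,0)$, and all the linear terms, have the form allowed in (5.2). By the Moser estimates, the commutators with $A(x,\xi)-A(x,0)$ and the derivatives of $Q_i$ are $O(t^{-4}\|v_j\|_s)$ in $L^2$. So the family $(\partial_y^\alpha v_j)_{|\alpha|\le s}$ satisfies (5.2) with
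$$\|F\|_{L^2}\lesssim t^{-4}\|v_j\|_s+\|f\|_{H^s}.$$
Let $\mathcal E$ be its energy $\mathcal E_0$. Then $\|v_j\|_s\lesssim t^{1/2}\mathcal E^{1/2}$. Lemma 5.1 and Gronwall's inequality give
$$\mathcal E(t)^{1/2}\le C_s\int_t^\infty(t'/t)^{C_s}\,t'^{3/2}\|f(t')\|_{H^s}\,dt'\le C_{s,k}\,t^{-k}\qquad\text{for every }k. \tag{5.5}$$
The constants do not depend on $j$ or on large $T$. Taking $s=3$ and $k=5$ improves the bootstrap assumption once $T$ is large. Thus all $v_j$ exist on one fixed $M_T$ and satisfy (5.5) for every $s$.

The undifferentiated system satisfies (5.2) with $F=|f|$, because $|Q_i|\lesssim t^{-4}(|v_j|+|\partial v_j|)$. So each $\mathcal E_n$ also decays faster than any power of $t$, uniformly in $j$. The equations bound the higher time derivatives. By Arzelà–Ascoli, a subsequence converges to a smooth solution $v$ of (5.4). Interpolation between the weighted $L^2$ bounds and the derivative bounds shows that $v$ is rapidly decreasing.

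We now have $E(g,\phi)=0$, and $(g,\phi)$ satisfies (5.1). Its gauge vector $W$ is rapidly decreasing and solves (4.1) with zero right side. This equation implies (5.2) with $\xi=W$, $\chi=0$ and $F=0$. Hence $W=0$, and $(g,\phi)$ is an admissible solution of (1.1).

## 6. Completion of the proof

### Asymptotics

The difference $\phi-\phi_\infty$ is the evaluation of an element of $\mathcal F^{3/2+\gamma}$ plus a rapidly decreasing function. The first part is supported in $r\le t$. This gives assertion 1.

For bounded $u$, evaluations of elements of $\mathcal F^k$ decrease rapidly. By (3.3), in that region
$$g=\eta+H/r+O(r^{-1-\gamma+\varepsilon}),$$
with all derivatives. Assertion 2 follows from (3.2) and (3.8).

### Completeness

By (5.1), $g$ is uniformly close to $\eta$, so the slices $t=\mathrm{const}$ are complete Cauchy surfaces. On each slice $\phi$ is Schwartz and $\partial^\alpha(g-\eta)=O(r^{-1-|\alpha|})$.

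Consider a future-directed causal geodesic with affine parameter $s$. Let $X=dx/dt=(1,z)$, and split $z=z_r\omega+z_\perp$. Causality gives $|z|^2\le1+C/t$. Since $du/dt=1-z_r$, we have
$$|z_\perp|^2\le2\frac{du}{dt}+\frac Ct,\qquad \Big|\frac{du}{dt}\Big|\le\frac{du}{dt}+\frac Ct.$$
The Christoffel symbols of $g$ equal the displayed term in (3.7) up to $O(t^{-1-\gamma/2})$. Using (3.2),
$$\Big|\frac d{dt}\log\frac{dt}{ds}\Big|=|\Gamma^0(X,X)|\lesssim\frac{\langle u\rangle^{-1-\gamma}}t\Big(\frac{du}{dt}+\frac Ct\Big)+t^{-1-\gamma/2}.$$
The function $\langle u\rangle^{-1-\gamma}$ has a bounded primitive. An integration by parts therefore shows that the right side has bounded integral in $t$. Thus $dt/ds$ is bounded above and below. The geodesic extends to $t=\infty$ and has infinite affine length. This proves assertion 3.

### Energy

In our units the ADM energy is
$$\lim_{R\to\infty}\frac12\oint_{r=R}(\partial_jg_{ij}-\partial_ig_{jj})\,\omega^i.$$
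Only $h$ contributes to the limit. The limit is independent of $t$, since $\partial^2h=O(r^{-3})$ locally uniformly in $t$. By the divergence theorem it equals the integral over a slice of
$$\tfrac12(\partial_i\partial_jh_{ij}-\Delta h_{jj})=\big(\operatorname{Ric}'(h)-\tfrac12\eta\operatorname{tr}\operatorname{Ric}'(h)\big)_{00}.$$
By (3.4), this expression is
$$\tfrac12|a|^2\tau^{-3}(V^0)^2+\zeta r^{-2}\mathfrak n+O(\rho^{-3}\langle u\rangle^{-1}).$$
On a slice, $dy=\tau^3\,dV/V^0$ inside the cone. The first term therefore contributes $\frac12\int|a|^2V^0\,dV$. As $t\to\infty$, the second contributes $\int\mathfrak n\,du\,d\omega=\frac14\int|N|^2\,du\,d\omega$. The integral of the error tends to zero. This proves assertion 4.

### Uniqueness

**Lemma 6.1.** *If a real profile $F\in\mathcal P^{1,0}$ has rapidly decreasing evaluation, then $F$ is rapidly decreasing.*

*Proof.* After subtracting the evaluation from $F$, we may assume the evaluation is zero. Then $F=p(x,\theta)-p(x,\Theta(x))$ with $p\in\mathcal F^1$. So $F$ vanishes outside the cone, and $|F|\lesssim(\tau/t)^n$ inside it. This gives $|F|\lesssim t^{-n/2}$ when $\tau\le t^{1/2}$.

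Suppose instead that $\tau\ge t^{1/2}$ and $t$ is large. By (1.2), $\vartheta$ is bounded, so $\frac d{ds}\Theta(x+sV)\ge\frac12$ for $s\ge0$. For fixed $\theta$, the function $s\mapsto F(x+sV,\theta)$ therefore has at least $n$ zeros in $[0,4\pi n]$. Its $n$th derivative is $O(\tau^{-n})$, because $\tau^n\partial_\tau^n$ is a polynomial in $Z_0$. Rolle's theorem gives $|F(x,\theta)|\lesssim\tau^{-n}\le t^{-n/2}$.

All derivatives of $F$ are bounded, so interpolation shows that they also decrease rapidly. ∎

Take two admissible solutions with profiles $U$ and $U'$. The evaluations of $E(U)$ and $E(U')$ are rapidly decreasing, so $E(U),E(U')\in Y_\infty$ by Lemma 6.1. Proposition 4.4 gives $U-U'\in X_\infty$. Hence the difference of the two solutions is rapidly decreasing.

Both solutions satisfy (5.1). Taking one of them as $(g_*,\phi_*)$, their difference solves (5.4) with $f=0$. For large $t$ it therefore satisfies (5.2) with $F=0$, and so it vanishes. This proves assertion 5 and completes the proof of the theorem. ∎
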